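\documentclass[12pt]{amsart}
\usepackage[T1]{fontenc}
\usepackage{amsmath,amsthm,amssymb,enumerate,url}
\usepackage[colorlinks=true, linkcolor=blue, citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem*{qquestion}{Question}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}

\newcommand\Z{\mathbb Z}
\newcommand\R{\mathbb R}
\newcommand\HH{\mathbb H}
\newcommand\OO{\mathcal O}
\newcommand\RR{\mathcal R}

\begin{document}

\title{Quasimorphisms and pseudo-Anosov flows with perfect fits}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
For every pseudo-Anosov flow on a closed 3-manifold we construct a quasimorphism that is
coarsely nondecreasing along flowlines, and that tends to infinity along every forward ray
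whose stable leaf makes no perfect fit. On the remaining rays every coarsely nondecreasing
quasimorphism is bounded. This extends a theorem of Calegari and Zung, who assume that the
manifold is hyperbolic and that there are no perfect fits. We also show that a quasigeodesic
pseudo-Anosov flow on a closed hyperbolic 3-manifold has asymptotically $e^{DT}/DT$ closed
orbits of hyperbolic length at most $T$, where $D$ is equal to the Hausdorff dimension of the
set of endpoints of flowlines, and that $1<D<2$.
\end{abstract}

\maketitle
\setcounter{tocdepth}{1}
\tableofcontents

\section{Introduction}

Let $X$ be a pseudo-Anosov flow on a closed connected 3-manifold $M$, with lift $\tilde X$ to
the universal cover $\tilde M$, and put $G=\pi_1(M)$. If $X$ has a cross section, the dual
cohomology class serves as a clock: it gives a function on $\tilde M$ that increases along
flowlines. A quasimorphism on $G$ also gives a function on $\tilde M$, and may serve as a
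clock when there is no cross section. Call it {\em monotone} for $X$ if it never drops by more
than a fixed constant along a flowline.

\begin{qquestion}
Along which rays of $\tilde X$ can a monotone quasimorphism tend to infinity?
\end{qquestion}

Calegari--Zung \cite[Theorem~2.10]{CZ} show that if $M$ is hyperbolic and $X$ has no perfect
fits, the answer is all of them. They construct a quasimorphism that grows linearly along
every flowline, call such quasimorphisms {\em adapted} to $X$, and show that these form an
open convex cone. Their construction counts segments in a Cayley graph. It relies on the
hyperbolicity of $G$, and on Fenley's theorem \cite{Fenley_ideal} that flows without perfect
fits are quasigeodesic. A general pseudo-Anosov flow may live on a toroidal manifold, may fail
to be quasigeodesic, and may have a pair of flowlines that run side by side in opposite
directions.

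Our main theorem (Theorem~\ref{theorem:main}) answers the question with no hypothesis on $M$
or $X$. There is a single monotone quasimorphism $\phi$ that tends to $+\infty$ along every
forward ray whose stable leaf makes no perfect fit, and on all other forward rays every
monotone quasimorphism is bounded. It follows that the homogenization of $\phi$ is positive on
a closed orbit unless some multiple of that orbit is freely homotopic to a closed orbit
traversed backwards. It also follows that $\phi$ grows linearly on every compact invariant set
without perfect fits. The monotone quasimorphisms form a closed convex cone, dual to the
closed orbits. When there are no perfect fits this is the closure of the cone of
Calegari--Zung.

The construction takes place in the orbit space of $\tilde X$, and uses no geometry of $G$. We
define configurations of leaves called {\em gates}, which flowlines can pass through in one
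direction only, and we count nested chains of gates. The bookkeeping is that of Bowditch's
annulus systems \cite{Bowditch}, antisymmetrized in the manner of Fujiwara's counting
quasimorphisms \cite{Fujiwara}. The main point is that two gates never cross
(Proposition~\ref{proposition:no_crossing}). Since we do not assume that flowlines are
quasigeodesic, we obtain a short new proof of Fenley's theorem, and a version of it for
invariant subsets of arbitrary flows (Corollary~\ref{corollary:quasigeodesic}).

Barthelm\'e--Mann--Paulet--Zalloum \cite{BMPZ} also extract coarse geometry from the orbit
space of a general pseudo-Anosov flow. Closed orbits act elliptically on their quasi-tree, so
it does not record progress along the flow.

\medskip

In the second part of the paper $M$ is hyperbolic, and we count closed orbits by the length of
their geodesic representatives. Let $Z^\pm\subset S^2_\infty$ be the sets of forward and
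backward endpoints of flowlines. For flows without perfect fits, Calegari--Zung
\cite[Theorem~3.4]{CZ} prove that the exponential growth rate $D$ satisfies
$D\le \dim_H Z^\pm<2$, and their computations suggest that the first inequality is close to
sharp. We prove that it is an equality, that $D>1$, and that the number of orbits of length at
most $T$ is asymptotic to $e^{DT}/DT$ (Theorem~\ref{theorem:count}). These statements hold for
all quasigeodesic pseudo-Anosov flows, perfect fits allowed. By Fenley \cite{Fenley_Anosov}
this includes every Anosov flow on $M$ that is not $\R$-covered.

The method follows Bowen's work on quasicircles \cite{Bowen_quasicircles}. The bound $D<2$
uses the theorem of Fenley--Mann--Potrie \cite{FMP} that $Z^\pm$ have measure zero.
Dicks--Porti \cite{Dicks_Porti} related dimension to a growth rate in one cusped example, the
Gieseking manifold. For word length, a gap in the growth rate is proved in \cite{CZ}, and in
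\cite{BMPZ} for all flows on $M$ that are not $\R$-covered. Theorem~\ref{theorem:count} says
nothing about flows that are not quasigeodesic, and we do not know whether $D$ can be
arbitrarily close to $1$ or to $2$.

\section{Monotone quasimorphisms}\label{section:monotone}

\subsection{Quasimorphisms}

See \cite{Calegari_scl} for background. A function $\psi:G\to\R$ is a {\em quasimorphism} if
its {\em defect} $D(\psi):=\sup_{g,h}|\psi(gh)-\psi(g)-\psi(h)|$ is finite. It is a bounded
distance from a unique homogeneous quasimorphism $\bar\psi$, which is a class function. Let
$Q(G)$ be the space of homogeneous quasimorphisms, with the norm
$\|\psi\|=D(\psi)+\max_{a\in S}|\psi(a)|$, where $S$ is a finite generating set. Then
$|\psi(g)|$ is at most $\|\psi\|$ times the word length of $g$.

Fix a Riemannian metric on $M$ and a basepoint $x_*\in\tilde M$. For each $x\in\tilde M$
choose $g(x)\in G$ with $d(x,g(x)x_*)\le\operatorname{diam}M$, and put $\psi(x)=\psi(g(x))$.
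There is a constant $C$ such that
\begin{equation}\label{equation:coarse}
\begin{gathered}
|\psi(y)-\psi(x)|\le C(d(x,y)+1),\\
|(\psi(gy)-\psi(gx))-(\psi(y)-\psi(x))|\le C
\end{gathered}
\end{equation}
for all $x,y\in\tilde M$ and $g\in G$. For $\psi\in Q(G)$ we may take $C$ to be a fixed
multiple of $\|\psi\|$.

\begin{definition}[Monotone and adapted]
A quasimorphism $\psi$ is {\em monotone} for $X$ if $\psi(\tilde X_t x)-\psi(x)$ is bounded
below, over all $x\in\tilde M$ and $t\ge 0$. It is {\em adapted} to a compact invariant set
$K\subset M$ if there are $a>0$ and $b$ with $\psi(\tilde X_tx)-\psi(x)\ge at-b$ for all $x$
over $K$ and all $t\ge0$.
\end{definition}

For $K=M$ this is the notion of \cite{CZ}.

\subsection{The orbit space}

General references are \cite{Barthelme_Mann, Fenley_good}. The space $\OO$ of flowlines of
$\tilde X$ is a plane \cite{Fenley_Mosher}, with $G$-invariant stable and unstable singular
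foliations. Each leaf is a properly embedded line or $k$-pronged star with $k\ge3$, and
nonsingular leaves are dense. A stable leaf and an unstable leaf meet at most once. We write
$s(o)$ and $u(o)$ for the leaves through $o\in\OO$.

A {\em rectangle} is an embedded copy of $[0,1]^2$ whose vertical segments are stable and whose
horizontal segments are unstable. It may have singular points on its boundary. Every stable
leaf that meets a rectangle meets every unstable leaf that meets it. By an index count, a disk
bounded by two stable and two unstable segments, alternating and with convex corners, is a
rectangle. A {\em perfect fit} is a properly embedded rectangle with one corner removed. The
two leaves containing its noncompact sides are said to {\em make} the perfect fit. An
invariant set $K\subset M$ {\em has no perfect fits} if no leaf through a flowline over $K$
makes one.

We use the following known facts. Each remains true when time is reversed, which exchanges the
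two foliations.

\begin{enumerate}[(O1)]
\item {\em Asymptotic flowlines.} Let $\Sigma\subset\tilde M$ be a continuous section over a
rectangle, and let $\epsilon>0$. There is $t_0$ such that if $x,y\in\Sigma$ lie on the same
stable leaf and $t\ge t_0$, then $\tilde X_tx$ is within $\epsilon$ of the flowline through
$y$.

\item {\em Markov partitions} \cite{Ratner, Brunella, Iakovoglou}. There is a $G$-invariant
family $\RR$ of compact transversals in $\tilde M$, with finitely many orbits, each projecting
homeomorphically to a rectangle that we denote by the same letter. Draw an edge $R\to R'$ when
the first return map takes a vertical subrectangle of $R$ onto a horizontal subrectangle of
$R'$. In this case every stable leaf meeting $R'$ meets $R$, and every unstable leaf meeting
$R$ meets $R'$. Every flowline $o$ has an {\em itinerary}: a directed path $(R_n)_{n\in\Z}$ of
transversals which it meets in order, at time intervals bounded above and below. The
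horizontal segments of the $R_n$ through $o$ are nested, and shrink to $o$ as $n\to+\infty$.
Every bi-infinite directed path is the itinerary of a unique flowline. Closed directed paths
in the finite graph $\Gamma=\RR/G$ determine closed orbits, and with finitely many exceptions
this is a bijection between primitive cycles and primitive closed orbits.

\item {\em Product regions} \cite{Fenley_branching, Fenley_good}. A {\em product region} is a
family of proper rays of one foliation, issuing to one side from all the points of a
nondegenerate segment of the other, such that a leaf crossing one ray crosses them all. If
there is a product region, then $X$ is orbit equivalent to a suspension Anosov flow. Such a
flow has no perfect fits.

\item {\em Scalloped regions} \cite{Fenley_branching, Barbot_Fenley}; see also
\cite[\S2]{BFM}. Suppose that one sequence of unstable leaves converges to infinitely many
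distinct leaves $v_1,v_2,\dots$. Then the $v_i$ lie in the boundary of a scalloped region. If
$s_i$ is a stable leaf crossing $v_i$, then every limit leaf of the $s_i$ is a boundary leaf
of this region, and in particular makes a perfect fit.

\item {\em Periodic perfect fits} \cite{Fenley_good, Barthelme_Mann}. If a leaf through a lift
of a closed orbit $\gamma$ makes a perfect fit, then this lift is a corner of a lozenge, and a
positive multiple of $\gamma$ is freely homotopic to a negative multiple of a closed orbit.
\end{enumerate}

\subsection{Counting chains}

Let $\Omega$ be a $G$-set, and let $\mathcal A$ be a $G$-invariant family of ordered pairs
$A=(A^-,A^+)$ of disjoint subsets of $\Omega$. As in \cite{Bowditch}, write $A<B$ if
$A^+\cup B^-=\Omega$. This implies $A^-\subset B^-$ and $B^+\subset A^+$. For subsets $U,V$ of
$\Omega$, let $c(U,V)$ be the supremum of the lengths $n$ of chains $A_1<\dots<A_n$ with
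$U\subset A_1^-$ and $V\subset A_n^+$, or $0$ if there is no such chain. We abbreviate $\{x\}$
to $x$ and $\{x,y\}$ to $xy$. Say that $A$ and $B$ {\em cross} if each of $A^-$, $A^+$ meets
each of $B^-$, $B^+$.

\begin{lemma}[Defect bound]\label{lemma:defect}
For all $x,y,z\in\Omega$ we have
\begin{equation}\label{equation:triangle}
c(x,y)\le c(x,yz)+c(xz,y)+1\le c(x,z)+c(z,y)+1.
\end{equation}
If $c$ is finite and no two members of $\mathcal A$ cross, then $\Phi(x,y):=c(x,y)-c(y,x)$
satisfies
$$|\Phi(x,y)+\Phi(y,z)+\Phi(z,x)|\le 9.$$
In particular $g\mapsto\Phi(x,gx)$ is a quasimorphism of defect at most $9$.
\end{lemma}
\begin{proof}
Take a chain $A_1<\dots<A_n$ from $x$ to $y$. Let $i$ be the last index with $z\in A_i^+$, or
$0$ if there is none. Then $z\in A_{i+2}^-$ if $i+2\le n$. So $c(x,yz)\ge i$ and
$c(xz,y)\ge n-i-1$, which gives \eqref{equation:triangle}.

Now assume that no two members cross. We claim that
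$$c(x,y)\ge c(x,yz)+c(xz,y)-2.$$
Take chains $A_1<\dots<A_a$ from $x$ to $yz$ and $B_1<\dots<B_b$ from $xz$ to $y$. Each is a
chain from $x$ to $y$, so we may assume $a,b\ge2$. If some $w$ lies in neither $A_{a-1}^+$ nor
$B_2^-$, then
$$x\in A_a^-\cap B_1^-,\quad y\in A_a^+\cap B_1^+,\quad z\in A_a^+\cap B_1^-,\quad
w\in A_a^-\cap B_1^+,$$
so $A_a$ and $B_1$ cross. Hence $A_{a-1}<B_2$, and the claim follows by concatenation.

Put $m_x=c(x,yz)-c(yz,x)$, and define $m_y$ and $m_z$ similarly. The two estimates give
$|\Phi(x,y)-(m_x-m_y)|\le3$. Now sum cyclically.
\end{proof}

\subsection{Gates}

A {\em stable half-plane} is the closure of a component of the complement of a nonsingular
stable leaf in $\OO$. It is a union of stable leaves. Unstable half-planes are defined in the
same way.

A {\em center} is a point $o\in\OO$ whose two leaves contain no singular point other than
possibly $o$. It has $k\ge2$ stable prongs and $k$ unstable prongs, which are proper rays. In
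cyclic order we call them $\sigma^0,\upsilon^0,\sigma^1,\upsilon^1,\dots$, with superscripts
taken mod $k$.

A {\em future cap} on $\sigma^j$ is an unstable half-plane that does not contain $o$ and whose
boundary crosses $\sigma^j$. A {\em past cap} on $\upsilon^j$ is a stable half-plane that does
not contain $o$ and whose boundary crosses $\upsilon^j$. Any two caps on the same prong are
nested. A {\em future collar} $F=\bigcup_jF^j$ consists of one cap on each stable prong, and a
{\em past collar} $P=\bigcup_jP^j$ consists of one cap on each unstable prong. The caps of a
collar are disjoint. The only caps of $F$ that $P^j$ can meet are the {\em adjacent} ones
$F^j$ and $F^{j+1}$, and adjacent caps meet if and only if their boundary leaves do.

Say that $F$ and $P$ are {\em linked} if every pair of adjacent caps meets. In this case
$\OO-(F\cup P)$ is the interior of a compact polygon, made of $2k$ rectangles with a common
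corner at $o$. The only possible singular point in this polygon is $o$. Since leaves are
proper, we have:
\begin{itemize}
\item[($*$)] if $F$ and $P$ are linked, a stable leaf that misses $P$ lies in $F$ outside a
compact set, and an unstable leaf that misses $F$ lies in $P$ outside a compact set.
\end{itemize}

\begin{definition}[Gate]
Let $o$ be a center with $k$ stable prongs, and put $N=k+4$. A {\em gate} at $o$ is a sequence
$P_0,F_0,P_1,F_1,\dots,P_N,F_N$ of past and future collars at $o$, such that $P_i$ is disjoint
from $F_i$, and $F_i$ is linked with $P_{i+1}$.
\end{definition}

Because caps on a prong are nested, the $P_i$ increase and the $F_i$ decrease. So $P_i$ and
$F_m$ are disjoint for $i\le m$ and linked for $i>m$. Reversing time, and replacing $i$ by
$N-i$, takes gates to gates.

\begin{lemma}[Position of a half-plane]\label{lemma:position}
Let $F$ and $P$ be linked, and let $H$ be an unstable half-plane that contains no cap of $F$.
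Then $H\subset F$ or $H\subset P$.
\end{lemma}
\begin{proof}
Suppose that $\partial H$ meets $F$, so that it lies in a cap $F^j$. The connected set
$\OO-F^j$ misses $\partial H$. It contains another cap of $F$, so it is not contained in $H$.
Therefore $H\subset F^j$.

Suppose that $\partial H$ misses $F$. Since $H$ contains no cap, it is disjoint from $F$. If
$H\not\subset P$, there is a nonsingular stable leaf through a point of
$\operatorname{int}H-P$. This leaf misses $P$, so by ($*$) both its ends lie in $F$. Then it
crosses $\partial H$ twice, which is impossible.
\end{proof}

\begin{lemma}[Containing a cap]\label{lemma:cap}
Let $(P_i,F_i)$ be a gate. A future collar, with any center, that meets both $P_1$ and
$F_{N-1}$ contains a cap of $F_2$. A past collar that meets both $P_1$ and $F_{N-1}$ contains a
cap of $P_{N-2}$.
\end{lemma}
\begin{proof}
By symmetry it suffices to treat a future collar $F'$, with center $o'$. Suppose that it
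contains no cap of $F_2$, and hence no cap of $F_1$. Let $H$ be a cap of $F'$ that meets
$P_1$. Then $H\not\subset F_1$, so Lemma~\ref{lemma:position} applied to $F_1,P_2$ gives
$H\subset P_2$. Let $H'$ be a cap of $F'$ that meets $F_{N-1}\subset F_3$. Then
$H'\not\subset P_3$, so the same lemma applied to $F_2,P_3$ gives $H'\subset F_2$. The leaf
$s(o')$ meets both $H$ and $H'$. So it lies in $P_2$ and meets $F_2$, although these are
disjoint.
\end{proof}

Let $\Omega$ be any $G$-invariant set of rectangles. A gate determines a pair $A=(A^-,A^+)$ by
$$A^-=\{Q\in\Omega: Q\cap P_0\ne\emptyset\},\qquad A^+=\{Q\in\Omega:Q\cap F_N\ne\emptyset\}.$$
If a rectangle meets a past collar and a future collar, then it meets a stable leaf of the
first and an unstable leaf of the second, so the collars intersect. In particular $A^-$ and
$A^+$ are disjoint. We also refer to $A$ as a gate.

\begin{proposition}[Gates do not cross]\label{proposition:no_crossing}
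No two gates cross.
\end{proposition}
\begin{proof}
Suppose that $A$ and $A'$ cross, and use primes for the data of $A'$. A rectangle in
$A^-\cap A'^+$ shows that $P_0$ meets $F'_{N'}$, and similarly $F_N$ meets $P_0'$. A stable
leaf through a rectangle in $A^+\cap A'^+$ meets $F_N$ and $F'_{N'}$, so it misses $P_N$ and
$P'_{N'}$. By ($*$) its ends lie in $F_{N-1}\cap F'_{N'-1}$. Similarly $P_1$ meets $P_1'$.

Thus each of $P_1'$ and $F'_{N'-1}$ meets each of $P_1$ and $F_{N-1}$. By
Lemma~\ref{lemma:cap},
\begin{equation}\label{equation:caps}
F'_{N'-1}\text{ contains a cap of }F_2,\qquad P_1'\text{ contains a cap of }P_{N-2}.
\end{equation}
If $k=2$, every cap of $F_2$ meets every cap of $P_{N-2}=P_4$. This is a contradiction, since
$P'_1$ and $F'_{N'-1}$ are disjoint.

So $k\ge3$, and $o$ is singular. By \eqref{equation:caps} the leaf $s(o)$ meets $F'_{N'-1}$, so
it misses $P'_{N'-1}$. Likewise $u(o)$ meets $P_1'$, so it misses $F_1'$. Hence $o$ lies in the
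polygon cut out by the linked collars $F_1'$ and $P'_{N'-1}$. It follows that $o=o'$ and
$N=N'$.

We now compare the two gates one prong at a time. Number the prongs so that
$F'^{\,0}_{N-1}\supset F^0_2$. Suppose that $F'^{\,j}_{N-1-j}\supset F^j_{2+j}$ for some
$0\le j\le k-1$. The cap $P'^{\,j}_{N-1-j}$ then misses $F^j_{2+j}$, while $P^j_{3+j}$ meets
it. These two caps are nested, so
$$P'^{\,j}_{N-1-j}\subsetneq P^j_{3+j}.$$
Next, $F'^{\,j+1}_{N-2-j}$ meets $P'^{\,j}_{N-1-j}$ and hence meets $P^j_{3+j}$, while
$F^{j+1}_{3+j}$ misses $P^j_{3+j}$. So $F'^{\,j+1}_{N-2-j}\supset F^{j+1}_{3+j}$, and the
induction continues. Since $N-1-j\ge1$ and $3+j\le N-2$, we conclude that
$P'^{\,j}_1\subsetneq P^j_{N-2}$ for every $j$. This contradicts \eqref{equation:caps}.
\end{proof}

\subsection{Counting quasimorphisms from gates}

We now choose $\Omega$. The interiors of rectangles cover the connected set of nonsingular
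points of $\OO$. So any two rectangles are joined by a finite sequence of rectangles, each
containing or contained in the next. Fix $R_*\in\RR$. Choose such a sequence from $R_*$ to
$aR_*$ for each generator $a\in S$, and from $R_*$ to a representative of each orbit in $\RR$.
Let $\Omega$ be the set of translates of all the rectangles used. It has finitely many orbits,
it contains the Markov rectangles, and any two of its members are joined by a sequence of
inclusions within $\Omega$.

Let $\mathcal A$ be the family of all gates. If $Q\subset Q'$ then $c(Q,Q')=c(Q',Q)=0$, since
otherwise $Q'$ would lie on both sides of some gate. By \eqref{equation:triangle}, $c$ is
finite. So Lemma~\ref{lemma:defect} and Proposition~\ref{proposition:no_crossing} show that
$$\phi(g):=c(R_*,gR_*)-c(gR_*,R_*)$$
is an integer-valued quasimorphism of defect at most $9$. Since $\RR$ has finitely many orbits,
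the same lemma gives
\begin{equation}\label{equation:compare}
\phi(y)-\phi(x)=\Phi(R,R')+O(1)
\end{equation}
whenever $x,y\in\tilde M$ lie on transversals $R,R'\in\RR$.

\begin{lemma}[Gates are one-way]\label{lemma:monotone}
If $(R_n)$ is an itinerary and $m\le n$, then $c(R_n,R_m)=0$. Consequently $\phi$ is monotone.
\end{lemma}
\begin{proof}
Every stable leaf that meets $R_n$ meets $R_m$. So if $R_n\in A^-$ then $R_m\in A^-$, and
$R_m\notin A^+$. Thus $\Phi(R_m,R_n)=c(R_m,R_n)\ge0$, and we apply \eqref{equation:compare}.
\end{proof}

The next two lemmas produce gates along a flowline.

\begin{lemma}[The next future collar]\label{lemma:future}
Suppose that $\OO$ has no product region, and that $o$ is a center whose stable leaf makes no
perfect fit. Then every past collar $P$ at $o$ is disjoint from some future collar at $o$.
\end{lemma}
\begin{proof}
Let $\sigma$ be a stable prong and $H$ a cap of $P$ on an adjacent prong. It suffices to find
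an unstable leaf that crosses $\sigma$ and misses $\partial H$, since all leaves crossing
$\sigma$ further out then miss $\partial H$ too.

Suppose that there is none. The unstable segments from $\sigma$ to $\partial H$ then fill a
strip $[0,1]\times[0,\infty)$, foliated as a product, with $\sigma=\{0\}\times[0,\infty)$. Each
vertical $\{x\}\times[0,\infty)$ is either a proper ray or converges to a point of $\OO$. Let
$W\subset(0,1)$ be the set of $x$ for which it converges. The local model at a limit point
shows that $W$ is open, and that the limit points over a component of $W$ form an arc in an
unstable leaf. Since there are no product regions, $W$ is dense.

If $W$ contains an interval $(0,\delta)$, the corresponding arc is a ray that makes a perfect
fit with $\sigma$. Otherwise infinitely many components of $W$ accumulate at $0$. They give
unstable leaves $v_i$, all of which are limits of the horizontals of the strip. These leaves
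are distinct, because a leaf containing two of the arcs would trap a proper vertical in a
compact disk. The verticals crossing $v_i$ accumulate on $\sigma$, so by (O4) the leaf $s(o)$
makes a perfect fit. Both cases contradict the hypothesis.
\end{proof}

\begin{lemma}[The next past collar]\label{lemma:past}
Let $F$ be a future collar at a center $o$. If the boundary leaves of a past collar $P$ cross
the unstable prongs close enough to $o$, then $P$ is linked with $F$, and every $Q\in\Omega$
meets $F\cup P$.
\end{lemma}
\begin{proof}
In each quadrant at $o$ there is a rectangle $[0,1]^2$ with corner $o=(0,0)$ and with top side
in $\partial F$. If $P$ is close to $o$, its boundary crosses this rectangle in a vertical
$\{\delta\}\times[0,1]$ with $\delta$ small. So $P$ is linked with $F$.

As $\Omega$ has finitely many orbits, there is $\epsilon>0$ such that every $Q\in\Omega$
contains the projection of an open $\epsilon$-ball in $\tilde M$. It is therefore enough to
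show that every point of $\tilde M$ is at distance less than $\epsilon$ from the preimage of
$F\cup P$. Fix a section over each of the rectangles above, and let $t_0$ be given by (O1) for
both time directions. Consider a point $\tilde X_tx$, where $x$ lies in the section over
$[0,\delta]\times[0,1]$. If $t\ge t_0$, it is $\epsilon$-close to a flowline in $\partial F$.
If $t\le -t_0$, it is $\epsilon$-close to a flowline in $\partial P$. If $|t|\le t_0$ and
$\delta$ is small enough, it is $\epsilon$-close to a flowline in $\partial P$ by uniform
continuity.
\end{proof}

\begin{proposition}[Progress along flowlines]\label{proposition:progress}
Suppose that $\OO$ has no product region. If a stable leaf makes no perfect fit, then
$\phi\to+\infty$ along every forward ray in it. If an unstable leaf makes no perfect fit, then
$\phi\to-\infty$ along every backward ray in it.
\end{proposition}
\begin{proof}
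Reversing time replaces $\phi$ by $-\phi$, so we need only treat a stable leaf. Forward rays in
the leaf are asymptotic, so we may choose the flowline. Take a center $o$ in the leaf: the
singular point if there is one, and otherwise any point on a nonsingular unstable leaf. Let
$(R_n)$ be an itinerary of $o$.

Start with a past collar so close to $o$ that it meets $R_0$, and apply
Lemmas~\ref{lemma:future} and \ref{lemma:past} alternately. Cut the resulting infinite sequence
of collars into consecutive gates $A_1,A_2,\dots$. Then $R_0\in A_1^-$, and $A_i<A_{i+1}$ by
Lemma~\ref{lemma:past}.

The horizontal segments of the $R_n$ through $o$ shrink to $o$. So for fixed $i$ and all large
$n$ we have $R_n\notin A_{i+1}^-$, and hence $R_n\in A_i^+$. Thus $c(R_0,R_n)\to\infty$. Now
use Lemma~\ref{lemma:monotone} and \eqref{equation:compare}.
\end{proof}

\subsection{Perfect fits}

We show next that no monotone quasimorphism does better than $\phi$. Fenley also studies a
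perfect fit by taking limits along a flowline, in \cite[Theorem~B]{Fenley_quasigeodesic}.

\begin{proposition}[No progress at a perfect fit]\label{proposition:bounded}
If a stable leaf makes a perfect fit, then every monotone quasimorphism $\psi$ is bounded on
each forward ray in it. The same holds for unstable leaves and backward rays.
\end{proposition}
\begin{proof}
By (O3) there are no product regions. Let $\Pi$ be the perfect fit. Its vertical sides are a
proper ray $r$ in the given stable leaf, and a compact segment $J$. Its compact horizontal side
joins the initial point $o$ of $r$ to an endpoint $b$ of $J$. Choose $x\in\tilde M$ over $o$,
and choose $t_n\to\infty$ and $g_n\in G$ so that $g_n\tilde X_{t_n}x$ converges.

The proper rays $g_nr$ have convergent initial points. After passing to a subsequence, we may
therefore assume that they all cross a fixed small rectangle $Q$ from bottom to top, that they
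start outside $Q$, and that $g_n\Pi$ is always on the same side of $g_nr$. We may also assume
that the leaf $v_0$ containing the bottom of $Q$ is nonsingular.

Each unstable leaf $v$ through the interior of $Q$ meets $g_nr$, and so meets $g_nJ$ in a point
$a_n(v)$. If $a_n(v)$ left every compact set for every $v$, the parts of the $g_n\Pi$ made of
these leaves would exhaust a product region. So for some $v$, along a subsequence, $a_n(v)$
converges to a point $a\in v$. Choose a convergent sequence $y_n\in\tilde M$ with $y_n$ over
$a_n(v)$. Then
$$g_n^{-1}y_n=\tilde X_{\tau_n}z_n,$$
where $z_n$ lies in a fixed compact section over $J$.

We claim that $\tau_n$ is bounded above. If not, then by (O1) the distance from $g_n^{-1}y_n$
to the flowline $b$ tends to $0$ along a subsequence, so that $g_nb\to a$. But $g_nb$ lies on
the leaf $u(g_no)$, which is separated from $a$ by $v_0$. This proves the claim.

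Since $\psi$ is monotone, it follows that $\psi(g_n^{-1}y_n)$ is bounded above. The distance
from $g_n^{-1}y_n$ to $\tilde X_{t_n}x$ is bounded, so $\psi(\tilde X_{t_n}x)$ is bounded above
too. By monotonicity, $\psi$ is bounded on the whole forward ray of $x$, and hence on every ray
asymptotic to it. For the last statement, reverse time.
\end{proof}

\subsection{Proof of the main theorem}

\begin{theorem}[Monotone quasimorphism]\label{theorem:main}
Let $X$ be a pseudo-Anosov flow on a closed connected 3-manifold $M$, with fundamental group
$G$. There is a quasimorphism $\phi:G\to\Z$, monotone for $X$ and of defect at most $9$, with
the following properties.
\begin{enumerate}
\item If the stable leaf of a flowline of $\tilde X$ makes no perfect fit, then
$\phi\to+\infty$ along its forward ray. Otherwise every monotone quasimorphism is bounded on
this ray. The same holds for unstable leaves and backward rays, with $-\infty$ in place of
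$+\infty$.
\item For every closed orbit $\gamma$ we have $\bar\phi(\gamma)\ge0$. Equality holds if and
only if a positive multiple of $\gamma$ is freely homotopic to a negative multiple of a closed
orbit.
\item For a compact invariant set $K\subset M$ the following are equivalent: $K$ has no perfect
fits; $\phi$ is adapted to $K$; some monotone quasimorphism is adapted to $K$.
\end{enumerate}
Moreover, the monotone elements of $Q(G)$ form the closed convex cone
$$C_X(G)=\{\psi\in Q(G):\psi(\gamma)\ge0\text{ for every closed orbit }\gamma\}.$$
If $K$ has no perfect fits, the elements of $C_X(G)$ adapted to $K$ form a relatively open and
dense convex subcone.
\end{theorem}
\begin{proof}
If $\OO$ has a product region, then $X$ is orbit equivalent to a suspension and has no perfect
fits, and we let $\phi$ be the homomorphism dual to a cross section. Otherwise let $\phi$ be
the quasimorphism constructed above. Then (1) follows from
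Propositions~\ref{proposition:progress} and \ref{proposition:bounded}.

Monotonicity gives $\bar\phi(\gamma)\ge0$ for every closed orbit. If a positive multiple of
$\gamma$ is freely homotopic to a negative multiple of a closed orbit, it also gives
$\bar\phi(\gamma)\le0$. If not, then by (O5) and (1) the function $\phi$ is unbounded along a
lift of $\gamma$, so $\bar\phi(\gamma)>0$. This proves (2).

If a monotone quasimorphism is adapted to $K$, then $K$ has no perfect fits by (1). Conversely,
suppose that $K$ has no perfect fits. By (1) and \eqref{equation:coarse}, each $x$ over $K$ has
a neighborhood $U_x$ and a time $t_x\ge1$ such that
$$\phi(\tilde X_{t_x}y)-\phi(y)\ge1\quad\text{for all }y\in GU_x.$$
Finitely many of the sets $GU_x$ cover the preimage of $K$. So along any flowline over $K$ we
can gain $1$ in bounded time, and repeat. Hence $\phi$ is adapted to $K$, which proves (3).

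A monotone element of $Q(G)$ clearly lies in $C_X(G)$. Conversely, let $\psi\in C_X(G)$, and
consider a segment $R_0,\dots,R_n$ of an itinerary. Let $R_m=gR_0$ be its last term in the
orbit of $R_0$. Then $g$ is trivial or represents a positive multiple of a closed orbit. So
between $R_0$ and $R_m$ the function $\psi$ changes by $\psi(g)+O(1)$, which is bounded below.
Repeat the argument starting from $R_{m+1}$. The number of repetitions is at most the number of
vertices of $\Gamma$, so $\psi$ is monotone. The cone $C_X(G)$ is closed because evaluation at
a group element is continuous.

Finally, the quasimorphisms adapted to $K$ evidently form a convex cone. It is open, because
$\xi\in Q(G)$ changes by at most a fixed multiple of $\|\xi\|(t+1)$ along a flow segment of
duration $t$. If $\psi\in C_X(G)$ and $\epsilon>0$, then $\psi+\epsilon\bar\phi$ lies in
$C_X(G)$ and is adapted to $K$. This gives density.
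\end{proof}

If $X$ has no perfect fits, take $K=M$. We recover the existence of adapted quasimorphisms from
\cite{CZ}, and see that $C_X(G)$ is the closure of the cone that they form. (For $M$
hyperbolic, adapted quasimorphisms are also uniform, by \cite[Proposition~2.9]{CZ}.)

\begin{corollary}[Quasigeodesic subsets]\label{corollary:quasigeodesic}
Let $X$ be a pseudo-Anosov flow on a closed 3-manifold, and let $K$ be a compact invariant set
without perfect fits. Then the flowlines over $K$ are uniform quasigeodesics in $\tilde M$.
\end{corollary}
\begin{proof}
For $x$ over $K$ and $t\ge0$ we have
$$at-b\le\phi(\tilde X_tx)-\phi(x)\le C(d(x,\tilde X_tx)+1).\qedhere$$
\end{proof}

The case $K=M$ is due to Fenley \cite{Fenley_ideal}.

\section{Orbit counts}\label{section:counts}

\subsection{The exact growth rate}

From now on $M$ is a closed hyperbolic 3-manifold, and $X$ is a quasigeodesic pseudo-Anosov
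flow on $M$. The flowlines of $\tilde X$ are then uniform quasigeodesics in $\HH^3$, and their
forward and backward endpoints define continuous maps $e^\pm:\OO\to S^2_\infty$
\cite{Fenley_Mosher, Calegari_circles}. The map $e^+$ is constant on stable leaves, and $e^-$
is constant on unstable leaves. Put $Z^\pm=e^\pm(\OO)$. Since $M$ is atoroidal, $X$ is
transitive \cite{Mosher}. So the graph $\Gamma$ of (O2) is strongly connected, and it is not a
single cycle.

\begin{theorem}[Orbit count]\label{theorem:count}
Let $X$ be a quasigeodesic pseudo-Anosov flow on a closed hyperbolic 3-manifold. Let $N(X,T)$
be the number of primitive closed orbits whose geodesic representative has length at most $T$.
Then
$$N(X,T)\sim\frac{e^{DT}}{DT}\quad\text{as }T\to\infty,\qquad\text{where }
D=\dim_HZ^+=\dim_HZ^-.$$
Moreover $1<D<2$.
\end{theorem}

We first define $D$ symbolically. Choose points $p(R)\in R\subset\HH^3$ for $R\in\RR$,
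equivariantly. For a finite directed path $w$ in $\RR$ from $R$ to $R_w$, put
$|w|=d(p(R),p(R_w))$. An infinite directed path $\omega=(R_0,R_1,\dots)$ determines a stable
leaf, and hence a point $\xi(\omega)\in S^2_\infty$. Define
$$\rho(\omega)=\lim_{z\to\xi(\omega)}\big(d(p(R_0),z)-d(p(R_1),z)\big).$$
This descends to a function on the one-sided shift of $\Gamma$.

Let $w$ be the initial segment of $\omega$ with $n$ edges. As flowlines are uniform
quasigeodesics, $|w|$ grows linearly in $n$, and the geodesic ray from $p(R_0)$ to any point of
$e^+(R_w)$ passes within a bounded distance of $p(R_w)$. In the visual metric from $p(R_0)$ we
therefore have
\begin{equation}\label{equation:diameter}
\operatorname{diam}e^+(R_w)\le Ce^{-|w|}.
\end{equation}
It follows that $\rho$ is H\"older, and that its $n$th Birkhoff sum is $|w|+O(1)$. In
particular $\rho$ is cohomologous to a positive function. The sum of $\rho$ around a cycle is
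exactly the length of the corresponding closed geodesic.

Let $D>0$ be the number for which $-D\rho$ has pressure zero. We use two standard results.
First \cite{Bowen_book}, there is a Gibbs measure $\mu$, which gives the cylinder of paths
beginning with $w$ a mass
\begin{equation}\label{equation:Gibbs}
\mu[w]\asymp e^{-D|w|}.
\end{equation}
Second \cite[Chapter~6]{Parry_Pollicott}, if the $\rho$-lengths of cycles do not lie in a
discrete subgroup of $\R$, then the number of primitive cycles of $\rho$-length at most $T$ is
asymptotic to $e^{DT}/DT$.

\subsection{Hausdorff dimension}

Fix $R\in\RR$. Each path $w$ from $R$ determines a vertical subrectangle of $R$, made of the
verticals whose leaves meet $R_w$. For small $r>0$, let $W_r$ be the set of paths $w$ from $R$
such that $|w|\ge\log(1/r)$, and no proper initial segment of $w$ has this property. Then
$|w|=\log(1/r)+O(1)$ for $w\in W_r$. The corresponding cylinders partition the set of infinite
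paths from $R$, and the corresponding subrectangles tile $R$.

\begin{proposition}[Hausdorff measure]\label{proposition:measure}
The $D$-dimensional Hausdorff measure of $e^+(R)$ is positive and finite.
\end{proposition}
\begin{proof}
By \eqref{equation:Gibbs}, the set $W_r$ has $O(r^{-D})$ elements. The sets $e^+(R_w)$ for
$w\in W_r$ cover $e^+(R)$, and have diameter $O(r)$. So the measure is finite.

Suppose that $w\in W_r$ and that $e^+(R_w)$ meets a ball $B(\zeta,r)$. Then $p(R_w)$ is a
bounded distance from the point at distance $\log(1/r)$ along the ray from $p(R)$ to $\zeta$.
This leaves boundedly many possibilities for $R_w$. Furthermore $R_w$ determines the
subrectangle of $w$, and so determines $w\in W_r$. Restrict $\mu$ to the paths from $R$ and
push it forward by $\xi$. The result is a nonzero measure on $e^+(R)$ that gives every ball of
radius $r$ mass $O(r^D)$. By the mass distribution principle, the Hausdorff measure is
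positive.
\end{proof}

A nondegenerate horizontal segment in $R$ crosses the subrectangle of some $w$. So its image
under $e^+$ contains $e^+(R_w)$, and is infinite. By reversing time, we see that $e^-$ has
infinite image on every nondegenerate vertical segment.

\subsection{Round circles}

Call $g\in G$ a {\em loop} at $R$ if there is a nontrivial directed path from $R$ to $gR$.
Products of loops are loops. A loop translates a flowline in $R$, and since $\Gamma$ is
strongly connected, the flowlines arising in this way are dense in $R$.

\begin{lemma}[No round circles]\label{lemma:circles}
For no $R\in\RR$ is $e^+(R)$ contained in a round circle.
\end{lemma}
\begin{proof}
Suppose that $e^+(R)$ lies in a circle for some $R$. If $R\to R'$ then
$e^+(R')\subset e^+(R)$. So by strong connectivity, for every $R\in\RR$ the set $e^+(R)$ lies
in a circle $C(R)$. This circle is unique, and $C(gR)=gC(R)$. A loop $g$ at $R$ satisfies
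$e^+(gR)\subset e^+(R)$, so it preserves $C(R)$, and both its fixed points lie on $C(R)$. By
density, $e^-(R)\subset C(R)$ as well.

If two Markov rectangles share a nondegenerate segment of a leaf, then one of $e^\pm$ has
infinite image on that segment, so the two rectangles have the same circle. Each $o\in\OO$ has
a neighborhood covered by finitely many Markov rectangles that contain $o$. Near $o$, every
rectangle containing $o$ is a union of quadrants, and adjacent quadrants share a segment. So
all the Markov rectangles containing $o$ have the same circle, and this circle is a locally
constant function of $o$. It is therefore constant and $G$-invariant. This is impossible, since
$G$ is cocompact.
\end{proof}

\begin{proposition}[Dimension exceeds one]\label{proposition:one}
We have $D>1$.
\end{proposition}
\begin{proof}
The set $e^+(R)$ is connected and is not a point, so $D\ge1$. Suppose that $D=1$. Let $I$ be a
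horizontal segment across $R$, and let $I_w$ be its intersection with the subrectangle of $w$.
For small $r$, the paths in $W_r$ that extend $w$ cut $I_w$ into $O(e^{-|w|}/r)$ intervals, by
\eqref{equation:Gibbs}. Each has image of diameter $O(r)$, and the mesh tends to $0$ with $r$.
So the curve $e^+|I_w$ has length $O(e^{-|w|})$.

Parameterize $e^+|I$ by arclength, and choose a parameter at which it is differentiable with
derivative of length $1$. Use upper half-space coordinates in which the corresponding point of
the curve is $0$, and $p(R)$ is at height $1$ above it. Let $L$ be the tangent line. Choose
paths $w_n$ with $|w_n|\to\infty$ such that $I_{w_n}$ contains the chosen parameter. Then
$e^+(R_{w_n})=e^+(I_{w_n})$ lies within $O(e^{-|w_n|})$ of $0$, and within $o(e^{-|w_n|})$ of
$L$.

After passing to a subsequence, $R_{w_n}=g_nR'$ for a fixed $R'$. Let $\alpha_n$ be the
dilation by $e^{|w_n|}$. The points $\alpha_ng_np(R')$ stay in a compact subset of $\HH^3$, so
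a subsequence of $\alpha_ng_n$ converges to an isometry. This isometry maps $e^+(R')$ into $L$,
contradicting Lemma~\ref{lemma:circles}.
\end{proof}

The next argument is the usual one that relates lengths to cross ratios; compare \cite{DalBo}.

\begin{proposition}[Lengths are not discrete]\label{proposition:lengths}
The translation lengths $\ell(g)$ of the loops at $R$ do not lie in a discrete subgroup of
$\R$.
\end{proposition}
\begin{proof}
For $o,o'\in R$ define, using chordal distances,
$$\beta(o,o')=\log\frac{|e^+(o)-e^-(o')|\,|e^+(o')-e^-(o)|}
{|e^+(o)-e^-(o)|\,|e^+(o')-e^-(o')|}.$$
Each of the four factors is the distance between the two endpoints of a flowline in $R$. So
$\beta$ is finite and continuous. Let $g,h$ be loops that translate flowlines $o,o'\in R$.
Computing traces in $\mathrm{SL}(2,\mathbb C)$ gives
$$\ell(g^{2n}h^{2n})-\ell(g^{2n})-\ell(h^{2n})\longrightarrow2\beta(o,o').$$
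If all the lengths lie in a discrete subgroup, then by density $2\beta$ takes values in that
subgroup. Since $R\times R$ is connected and $\beta$ vanishes on the diagonal, $\beta=0$.

Choose distinct $\eta,\eta'\in e^-(R)$. Then $|\zeta-\eta'|/|\zeta-\eta|$ is independent of
$\zeta\in e^+(R)$. So $e^+(R)$ lies in a round circle, contradicting Lemma~\ref{lemma:circles}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{theorem:count}]
By Proposition~\ref{proposition:lengths}, the number of primitive cycles of $\rho$-length at
most $T$ is asymptotic to $e^{DT}/DT$. By (O2), this number differs from $N(X,T)$ by a bounded
amount.

The set $Z^+$ is the countable union of the sets $e^+(R)$. By
Proposition~\ref{proposition:measure}, it has dimension $D$ and positive $D$-dimensional
measure. Reversing time exchanges $Z^+$ with $Z^-$ and preserves $N(X,T)$, so
$\dim_HZ^-=D$ too.

The inequality $D>1$ is Proposition~\ref{proposition:one}. Finally, Fenley--Mann--Potrie
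\cite{FMP} show that the endpoints of the flowlines of any quasigeodesic pseudo-Anosov flow
form a set of Lebesgue measure zero: the geodesics that shadow flowlines form a proper closed
invariant subset of the unit tangent bundle of $M$, and the geodesic flow is ergodic. Since
$Z^+$ has positive $D$-dimensional measure, $D<2$.
\end{proof}

\begin{thebibliography}{99}
\bibitem{Barbot_Fenley}
T. Barbot and S. Fenley,
\emph{Pseudo-Anosov flows in toroidal manifolds},
Geom. Topol. {\bf 17} (2013), 1877--1954
\bibitem{BFM}
T. Barthelm\'e, S. Frankel and K. Mann,
\emph{Orbit equivalences of pseudo-Anosov flows},
\url{https://arxiv.org/abs/2211.10505}
\bibitem{Barthelme_Mann}
T. Barthelm\'e and K. Mann,
\emph{Pseudo-Anosov flows: a plane approach},
monograph, 2026
\bibitem{BMPZ}
T. Barthelm\'e, K. Mann, N. Paulet and A. Zalloum,
\emph{Pseudo-Anosov flows and the geometry of Anosov-like group actions},
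preprint, \url{https://arxiv.org/abs/2605.12837}
\bibitem{Bowditch}
B. Bowditch,
\emph{A topological characterisation of hyperbolic groups},
J. Amer. Math. Soc. {\bf 11} (1998), 643--667
\bibitem{Bowen_book}
R. Bowen,
\emph{Equilibrium states and the ergodic theory of Anosov diffeomorphisms},
Lecture Notes in Math. {\bf 470}, Springer, 1975
\bibitem{Bowen_quasicircles}
R. Bowen,
\emph{Hausdorff dimension of quasi-circles},
Publ. Math. IH\'ES {\bf 50} (1979), 11--25
\bibitem{Brunella}
M. Brunella,
\emph{Surfaces of section for expansive flows on three-manifolds},
J. Math. Soc. Japan {\bf 47} (1995), 491--501
\bibitem{Calegari_circles}
D. Calegari,
\emph{Universal circles for quasigeodesic flows},
Geom. Topol. {\bf 10} (2006), 2271--2298
\bibitem{Calegari_scl}
D. Calegari,
\emph{scl},
MSJ Memoirs {\bf 20}, Mathematical Society of Japan, 2009
\bibitem{CZ}
D. Calegari and J. Zung,
\emph{Quasimorphisms and pseudo-Anosov flows},
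arXiv preprint, June 2026
\bibitem{DalBo}
F. Dal'Bo,
\emph{Remarques sur le spectre des longueurs d'une surface et comptages},
Bol. Soc. Brasil. Mat. {\bf 30} (1999), 199--221
\bibitem{Dicks_Porti}
W. Dicks and J. Porti,
\emph{On the Hausdorff dimension of the Gieseking fractal},
Topology Appl. {\bf 126} (2002), 169--186
\bibitem{Fenley_branching}
S. Fenley,
\emph{The structure of branching in Anosov flows of 3-manifolds},
Comment. Math. Helv. {\bf 73} (1998), 259--297
\bibitem{Fenley_good}
S. Fenley,
\emph{Foliations with good geometry},
J. Amer. Math. Soc. {\bf 12} (1999), 619--676
\bibitem{Fenley_ideal}
S. Fenley,
\emph{Ideal boundaries of pseudo-Anosov flows and uniform convergence groups, with connections
and applications to large scale geometry},
Geom. Topol. {\bf 16} (2012), 1--110
\bibitem{Fenley_quasigeodesic}
S. Fenley,
\emph{Quasigeodesic pseudo-Anosov flows in hyperbolic 3-manifolds and connections with large
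scale geometry},
Adv. Math. {\bf 303} (2016), 192--278
\bibitem{Fenley_Anosov}
S. Fenley,
\emph{Non $\R$-covered Anosov flows in hyperbolic 3-manifolds are quasigeodesic},
\url{https://arxiv.org/abs/2210.09238}
\bibitem{FMP}
S. Fenley, K. Mann and R. Potrie,
\emph{Exotic codimension one Anosov flows},
preprint, \url{https://arxiv.org/abs/2605.25082}
\bibitem{Fenley_Mosher}
S. Fenley and L. Mosher,
\emph{Quasigeodesic flows in hyperbolic 3-manifolds},
Topology {\bf 40} (2001), 503--537
\bibitem{Fujiwara}
K. Fujiwara,
\emph{The second bounded cohomology of a group acting on a Gromov-hyperbolic space},
Proc. London Math. Soc. (3) {\bf 76} (1998), 70--94
\bibitem{Iakovoglou}
I. Iakovoglou,
\emph{Markov partitions for non-transitive expansive flows},
\url{https://arxiv.org/abs/2406.13666}
\bibitem{Mosher}
L. Mosher,
\emph{Dynamical systems and the homology norm of a 3-manifold I: efficient intersection of
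surfaces and flows},
Duke Math. J. {\bf 65} (1992), 449--500
\bibitem{Parry_Pollicott}
W. Parry and M. Pollicott,
\emph{Zeta functions and the periodic orbit structure of hyperbolic dynamics},
Ast\'erisque {\bf 187--188} (1990)
\bibitem{Ratner}
M. Ratner,
\emph{Markov partitions for Anosov flows on $n$-dimensional manifolds},
Israel J. Math. {\bf 15} (1973), 92--114
\end{thebibliography}
\end{document}
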